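\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\sq}[1]{\bigl\lVert#1\bigr\rVert_{L^4(\ell^2)}}
\newcommand{\st}{\,:\,}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\vf}{vf}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{A Stechkin type theorem for functions of bounded variation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the functions of bounded variation on the plane (in the sense of Ashton and Doust) are all Fourier multipliers of $L^p(\mR^2)$ if and only if $8/7<p<8$. For these $p$, every operator $T$ on a subspace of $L^p$ whose real and imaginary parts commute and generate bounded groups has a $BV(\sigma(T))$ functional calculus, whatever the shape of its spectrum. For the remaining $p\in(1,\infty)$ such an operator need not be an $AC(\sigma)$ operator for any set $\sigma$.
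\end{abstract}

\section{Introduction}

A Hilbert space operator $T$ is similar to a normal operator exactly when it can be written as $T=A+iB$, where $A$ and $B$ are commuting bounded operators with
\begin{equation}\label{group}
 M=\sup_{v\in\mR^2}\norm{e^{i(v_1A+v_2B)}}<\infty .
\end{equation}
This condition makes sense on any Banach space, and the operators which satisfy it are called \textbf{normal-equivalent}. On $L^p$ such an operator need not have a spectral measure, but when $B=0$ there is a good substitute. Stechkin's theorem says that a function of bounded variation on $\mR$ is a Fourier multiplier of $L^p(\mR)$ for $1<p<\infty$, and transference turns this into a functional calculus for the functions of bounded variation. This argument and its analogue on the circle supply the basic examples of well-bounded and trigonometrically well-bounded operators (see \cite{BG,BGM}).

To carry that theory over to operators with arbitrary complex spectrum, Ashton and Doust \cite{AD1} introduced an affine invariant notion of variation, and with it the algebras $BV(\sigma)$ and $AC(\sigma)$ on a compact plane set $\sigma$. In \cite{AD2} they studied the operators with an $AC(\sigma)$ functional calculus and raised two basic questions. Can $\sigma$ be replaced by the spectrum $\sigma(T)$? On a reflexive space, is there an integration theory which extends the calculus to the functions of bounded variation? Doust and Stoneham \cite{DS} approached the first question through Tietze type extension theorems, for spectra built from polygons and convex curves. The second has a positive answer for subsets of the line and for certain closed curves \cite{AD2,AlD}. What has been missing is a planar version of Stechkin's theorem. Without one, it is not clear whether the theory applies even to the generators of the translation group of $L^p(\mR^2)$, restricted to a square of frequencies.

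The main result of this paper, Theorem~\ref{main}, settles this. Writing $M_p$ for the algebra of Fourier multipliers of $L^p(\mR^2)$, we prove that for $1<p<\infty$,
\[
 BV(\mR^2)\subseteq M_p \qquad\text{if and only if}\qquad \tfrac87<p<8 .
\]
The theorem also gives the exact range for functions of bounded $q$-variation. It is therefore a planar counterpart of the theorems of Hirschman \cite{Hi} and of Coifman, Rubio de Francia and Semmes \cite{CRS}. The following example shows where the critical exponent comes from.

\begin{example}
Take $r$ strips of width $r^{-2}$ through the origin, with slopes evenly spread over $(0,1)$. Cut the part of each strip which lies over $[1,2]$ into $r$ equal pieces, and put a smooth bump of height $\pm1/r$ on each piece. The variation of the resulting function is bounded independently of $r$. For a suitable choice of signs, however, its norm in $M_p$ is at least a constant times $r^{4/p-7/2}$. The calculation is in Section~\ref{S:examples}, where many such functions are superimposed in order to reach the endpoint $p=8/7$.
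\end{example}

The consequence for spectral theory is Theorem~\ref{spectral}. If $8/7<p<8$, then every normal-equivalent operator $T$ on a closed subspace of an $L^p$ space has a $BV(\sigma(T))$ functional calculus, with a bound depending only on $p$ and $M$. Thus all these operators are $AC(\sigma)$ operators, and for them both of the above questions have positive answers, with no hypothesis on the spectrum. For every other $p\in(1,\infty)$ there is a normal-equivalent operator on $L^p$ with no $AC(\sigma)$ functional calculus at all. We do not treat the two questions for general $AC(\sigma)$ operators, although Corollary~\ref{interp} answers them for a further class which arises by interpolation.

In place of extension we use approximation. A duality argument shows that a function of bounded variation on any plane set is within $O(1/r)$ of a function which is constant on each face of an arrangement of $O(r\log r)$ lines. The problem is then to find how fast the multiplier norm of such a step function can grow with the number of lines. The critical estimate is in $L^4$. It combines the biorthogonality argument of Fefferman and C\'ordoba \cite{Fe,Co1} with the zone theorem of combinatorial geometry, and with a Littlewood--Paley inequality for arbitrary nonoverlapping triangles.

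Inequalities of this last kind go back to C\'ordoba \cite{Co2} for sectors, Rubio de Francia \cite{RF} for intervals, and Journ\'e \cite{Jo} for rectangles with sides parallel to the axes; see also \cite{KL}. The closest earlier result is that of Accomazzo, Di Plinio, Hagelstein, Parissis and Roncal \cite[Section 6]{ADHPR}, who used time-frequency analysis to obtain logarithmic bounds for rectangles in $N$ directions. A bound $N^\epsilon$ is enough here, and we give a short direct proof of it.

Sections~\ref{S:defs} and~\ref{S:approx} contain the definitions and the approximation theorem. The upper bounds are proved in Sections~\ref{S:square} and~\ref{S:step}, and the lower bounds in Section~\ref{S:examples}. These are assembled in Section~\ref{S:main}, and the final section deals with operators.

\section{Definitions and properties of $BV_q(\sigma)$}\label{S:defs}

We identify $\mR^2$ with $\mC$, and write $\zeta(\xi)=\xi_1+i\xi_2$ for the identity function. An affine function will always be real-valued and nonconstant. The letters $C$ and $c$ denote positive constants which may depend on the exponents in use and may change from line to line.

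Let $S=[z_0,\dots,z_n]$ be a finite list of points in the plane, and let $\gamma_S$ parameterize the polygonal path which visits them in order. The \textbf{variation factor} $\vf(S)$ is the largest number of connected components of $\gamma_S^{-1}(\ell)$ as $\ell$ ranges over all lines.

\begin{definition}
Let $\sigma\subseteq\mR^2$ be nonempty and let $1\le q<\infty$. For $f:\sigma\to\mC$ put
\[
 \var_q(f,\sigma)=\sup_S\Bigl(\frac1{\vf(S)}\sum_{k=1}^n|f(z_k)-f(z_{k-1})|^q\Bigr)^{1/q},
\]
where $S$ ranges over the finite lists of points of $\sigma$. The Banach space $BV_q(\sigma)$ consists of the functions for which
$\norm{f}_{BV_q(\sigma)}=\norm{f}_\infty+\var_q(f,\sigma)$ is finite.
\end{definition}

We omit the subscript when $q=1$. For compact $\sigma$ this is the Banach algebra $BV(\sigma)$ of \cite{AD1}, in the form given in \cite{DLS}, and $AC(\sigma)$ is the closure in $BV(\sigma)$ of the polynomials in $\xi_1$ and $\xi_2$. A functional calculus for $T\in B(X)$ on one of these algebras, or on $C^\infty(\mR^2)$, is a continuous unital homomorphism into $B(X)$ which sends $\zeta$ to $T$.

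We need one standard fact about variation \cite[Section 2]{DLS}. If $\lambda$ is affine and $h:\mR\to\mC$ has classical variation $V$, then
\begin{equation}\label{ridge}
 \var(h\circ\lambda,\mR^2)\le V .
\end{equation}
Applying this to truncations of the two coordinate functions shows that a Lipschitz function on a bounded set has variation at most a constant times its Lipschitz constant. Since the polynomials are dense in $C^\infty(\mR^2)$, restriction is a continuous map from $C^\infty(\mR^2)$ to $AC(\sigma)$ for every compact $\sigma$.

\begin{definition}
Let $\lambda_1,\dots,\lambda_r$ be affine functions. The \textbf{faces} of the arrangement of lines $\{\lambda_i=0\}$ are the nonempty level sets of the map $(\sgn\lambda_1,\dots,\sgn\lambda_r)$. The open faces are called \textbf{cells}. A \textbf{step function of order $r$} on $\sigma$ is the restriction to $\sigma$ of a function which is constant on each face of an arrangement of at most $r$ lines.
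\end{definition}

An arrangement of $r$ lines has $O(r^2)$ faces. The sum and the product of step functions of orders $r$ and $r'$ have order $r+r'$.

For a bounded measurable function $f$ on $\mR^2$, define $f(D)$ by $(f(D)g)\,\widehat{\ }=f\hat g$, and let $\norm{f}_{M_p}$ be the norm of $f(D)$ on $L^p(\mR^2)$. This norm is unchanged by invertible affine changes of the variable $\xi$, and by replacing $p$ with its conjugate exponent. We write $\Pi_E$ for $\chi_E(D)$, and use the same notation on the line. By M.~Riesz's theorem, the operators $\Pi_H$ for half-planes $H$ are uniformly bounded on $L^p$ when $1<p<\infty$. Finally, let
\begin{equation}\label{beta}
 \beta(p)=\max\Bigl\{2\Bigl|\frac1p-\frac12\Bigr|,\ 4\Bigl|\frac1p-\frac12\Bigr|-\frac12\Bigr\}.
\end{equation}
Note that $\beta(p)<1$ exactly when $8/7<p<8$.

\section{Approximating by step functions}\label{S:approx}

The first lemma replaces the supremum over lists by a single measure on lines. The idea of weighting lines is familiar from the theory of spanning trees with low crossing number \cite{ChW,HP}.

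\begin{lemma}\label{dual}
Suppose that $\sigma$ is finite and that $\var_q(f,\sigma)\le1$. Then there is a finitely supported probability measure $\mu$ on the lines which miss $\sigma$ such that
\[
 |f(\xi)-f(\eta)|^q\le\mu\{\ell\st\ell\text{ separates $\xi$ from $\eta$}\},\qquad \xi,\eta\in\sigma .
\]
\end{lemma}

\begin{proof}
We may assume that $\sigma$ has at least two points. Choose a finite set $\mathcal L$ of lines missing $\sigma$ which realizes every partition of $\sigma$ by such a line. For a list $S$ in $\sigma$, let $\kappa(S)$ be the largest number of segments of $\gamma_S$ crossed by one line of $\mathcal L$.

We claim that $\vf(S)\le\kappa(S)+1$. Given a line $\ell$, take parallel lines $\ell^+$ and $\ell^-$ on either side of it, closer to it than any point of $\sigma\setminus\ell$. Between consecutive components of $\gamma_S^{-1}(\ell)$ the path visits a point of $\sigma\setminus\ell$, and so crosses $\ell^+$ or $\ell^-$ at least twice. If there are $k$ components, then $2(k-1)\le2\kappa(S)$, as claimed.

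For a pair $e=\{\xi,\eta\}\subseteq\sigma$, let $d(e)=|f(\xi)-f(\eta)|^q$. Let $a(\ell,e)$ be $1$ if $\ell$ separates the pair, and $0$ otherwise. Given nonnegative integers $w_e$ and $n$, form a list which takes the pairs in turn, passing $nw_e$ times between the two points of $e$. At most $|\sigma|^2$ further segments are needed to move from pair to pair. The claim gives
\[
 n\sum_e w_ed(e)\le n\max_{\ell\in\mathcal L}\sum_ew_ea(\ell,e)+|\sigma|^2+1 .
\]
Divide by $n$ and let $n\to\infty$. By homogeneity and continuity,
\[
 \max_{\ell\in\mathcal L}\sum_ew_e\bigl(a(\ell,e)-d(e)\bigr)\ge0
\]
for every probability vector $(w_e)$. The minimax theorem now provides a probability measure $\mu$ on $\mathcal L$ with $\int a(\ell,e)\,d\mu(\ell)\ge d(e)$ for all $e$.
\end{proof}

We shall use the $\epsilon$-net theorem of Haussler and Welzl (\cite{HW}, \cite[Theorem 10.2.4]{Ma}). Given a probability measure on a finite set, a family of subsets of VC dimension at most $d$, and $r\ge2$, it provides at most $C_d\,r\log r$ points which between them meet every member of the family of measure at least $1/r$.

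\begin{theorem}\label{approx}
There is an absolute constant $C$ with the following property. If $\sigma\subseteq\mR^2$ is nonempty and $\var_q(f,\sigma)\le1$, then for each $k\ge1$ there is a step function $f_k$ on $\sigma$ of order $Ck2^k$ with
\[
 \norm{f-f_k}_\infty\le2^{-k/q}.
\]
\end{theorem}

\begin{proof}
Call a pair $\xi,\eta\in\sigma$ \emph{distant} if $|f(\xi)-f(\eta)|^q>2^{-k}$. Let $F\subseteq\sigma$ be finite, and let $\mu$ be the measure given by Lemma~\ref{dual} for $f|F$. Consider the sets of lines $\{\ell\st\ell\text{ separates $\xi$ from $\eta$}\}$. The trace of such a set on $m$ given lines is determined by the faces containing $\xi$ and $\eta$, so there are $O(m^4)$ traces. The VC dimension of the family is therefore bounded by an absolute constant. By the $\epsilon$-net theorem there is a number $n=O(k2^k)$, independent of $F$, such that some $n$ lines separate all the distant pairs in $F$.

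Let $\mathcal H$ be the collection of convex subsets of $\mR^2$ whose complements are also convex. This is a closed subset of the compact space $\{0,1\}^{\mR^2}$. For finite $F\subseteq\sigma$, consider the tuples $(H_1,\dots,H_n)\in\mathcal H^n$ such that every distant pair in $F$ has exactly one point in some $H_i$. These form a nonempty closed set, which decreases as $F$ increases. By compactness, one tuple serves for all the distant pairs in $\sigma$.

If $H\in\mathcal H$ is neither empty nor the whole plane, then the separation theorem shows that $H$ is the union of an open half-plane and a subset of its boundary line. That subset is empty, a ray, or the whole line. Hence $H$ is a union of faces of an arrangement of two lines. We thus obtain an arrangement of at most $2n$ lines, no face of which contains a distant pair. On each face which meets $\sigma$, let $f_k$ be one of the values which $f$ takes there.
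\end{proof}

\section{Square functions for triangles}\label{S:square}

In this section $X\lessapprox Y$ means that $X\le C_\epsilon N^\epsilon Y$ for every $\epsilon>0$, where $C_\epsilon$ depends only on $\epsilon$. We write $\norm{(h_j)}_{L^\nu(\ell^2)}$ for the $L^\nu$ norm of $(\sum_j|h_j|^2)^{1/2}$, and $g$ denotes a Schwartz function. Sets are nonoverlapping if their interiors are disjoint. We shall use three known results.

\begin{enumerate}[label=(\Alph*)]
\item\label{A} (Rubio de Francia \cite{RF}, Journ\'e \cite{Jo}.) Let $2\le\nu<\infty$. If the sets $R_j$ are nonoverlapping intervals in $\mR$, or nonoverlapping rectangles in $\mR^2$ with sides parallel to the axes, then $\norm{(\Pi_{R_j}g)}_{L^\nu(\ell^2)}\le C_\nu\norm{g}_\nu$. By affine invariance the same holds for parallelograms with sides in two fixed directions.

\item\label{B} (Katz \cite{Ka}.) For a set $V$ of $N$ unit vectors, let
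\[
 \mathcal M_Vw(x)=\sup_{v\in V}\ \sup_{a>0}\frac1{2a}\int_{-a}^a|w(x+tv)|\,dt .
\]
Then the norm of $\mathcal M_V$ on $L^2(\mR^2)$ is at most $C\log(2N)$.

\item\label{C} Let $1<\nu<2$ and $0\le w\in L^2(\mR)$, and put $w^*=(\mathcal Mw^\nu)^{1/\nu}$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. For $h\in L^2\cap L^4(\mR)$, the integral $\int|\Pi_{(0,\infty)}h|^2w$ is bounded by each of
\[
 C_\nu\int|h|^2w^*\qquad\text{and}\qquad C_\nu\sum_{m\in\mZ}\int|\Pi_{(2^m,2^{m+1})}h|^2w^* .
\]
Indeed $w\le w^*$, and $w^*$ is an $A_1$ weight with constant depending only on $\nu$. So these are instances of the weighted inequality for the Hilbert transform \cite[Chapter 7]{Du} and of the weighted Littlewood--Paley theorem \cite{Ku}.
\end{enumerate}

The first lemma is a standard consequence of \ref{B} and \ref{C}. Let $\rho=2^{1/8}$.

\begin{lemma}\label{vector}
Suppose that the affine functions $\lambda_j$ have gradients in at most $N$ directions, and that $h_j\in L^2\cap L^4(\mR^2)$. Then
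\begin{align}
 \sq{(\Pi_{\{\lambda_j>0\}}h_j)_j}&\lessapprox\sq{(h_j)_j},\label{cut}\\
 \sq{(\Pi_{\{\lambda_j>0\}}h_j)_j}&\lessapprox\sq{(\Pi_{\{\rho^m<\lambda_j<\rho^{m+1}\}}h_j)_{j,m}}.\label{LP}
\end{align}
\end{lemma}

\begin{proof}
The square of the left-hand side is the supremum of $\sum_j\int|\Pi_{\{\lambda_j>0\}}h_j|^2w$ over $w\ge0$ with $\norm{w}_2\le1$. Let $V$ be the set of directions, and put $W=(\mathcal M_Vw^\nu)^{1/\nu}$. The estimates in \ref{C} are invariant under affine changes of the frequency variable. Apply them on the lines parallel to $\nabla\lambda_j$, and in the second estimate split each dyadic interval into eight and use the Cauchy--Schwarz inequality. This bounds the $j$th term by each of
\[
 C_\nu\int|h_j|^2W\qquad\text{and}\qquad 8C_\nu\sum_m\int|\Pi_{\{\rho^m<\lambda_j<\rho^{m+1}\}}h_j|^2W .
\]
The norm of $\mathcal M_V$ on $L^{3/2}$ is at most $CN$. Interpolating with \ref{B} shows that $\norm{W}_2\le C_\epsilon N^\epsilon$ once $\nu$ is close enough to $1$. Now sum over $j$ and apply the Cauchy--Schwarz inequality.
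\end{proof}

For the next lemma we arrange the slopes in a binary tree. The interactions which belong to any one node of the tree can be estimated by Journ\'e's theorem in a single coordinate system.

\begin{lemma}\label{parallelograms}
Let
\[
 P_j=\{\xi\st\xi_1\in I_j,\ |\xi_2-s_j\xi_1-c_j|\le b_j\}
\]
be a countable family of parallelograms whose slopes $s_j$ take at most $N$ values. Let $P_j^*$ be the set obtained on replacing $b_j$ by $2b_j$. If the sets $P_j^*$ are nonoverlapping, then $\sq{(\Pi_{P_j}g)_j}\lessapprox\norm{g}_4$.
\end{lemma}

\begin{proof}
We may assume that the family is finite. Put $F_j=|\Pi_{P_j}g|^2$ and $F=\sum_jF_j$. Then $F\in L^2$, and we must show that $\norm{F}_2\lessapprox\norm{g}_4^2$.

For $t\in\mR$ and $k\in\mZ$, let $P^t_{j,k}$ be the part of $P_j$ in the strip
\[
 \{\xi\st kb_j\le\xi_2-t\xi_1<(k+1)b_j\},
\]
and put $G_j^t=\sum_k|\Pi_{P^t_{j,k}}g|^2$. Let $R^t_{j,k}$ consist of the points of this strip which lie on a vertical line meeting $P^t_{j,k}$. This is a parallelogram whose sides are vertical or of slope $t$, and
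\begin{equation}\label{boxes}
 R^t_{j,k}\subseteq P_j^*,\qquad P^t_{j,k}=P_j\cap R^t_{j,k}.
\end{equation}

We claim that if $b_i\le b_j$, and $t$ lies in the closed interval with endpoints $s_i$ and $s_j$, then
\begin{equation}\label{pair}
 \int F_iF_j\le3\int F_iG_j^t .
\end{equation}
Fix $z\in\mR^2$, and let $\eta$ be the difference of two points of $P_j\cap(z-P_i)$. Then $|\eta_2-s\eta_1|\le2b_j$ for $s=s_i$ and for $s=s_j$, and hence for $s=t$. Thus $P_j\cap(z-P_i)$ meets at most three of the strips. In other words, $z$ lies in at most three of the sets $P_i+P^t_{j,k}$. These sets carry the Fourier transforms of the products $\Pi_{P_i}g\cdot\Pi_{P^t_{j,k}}g$, so \eqref{pair} follows from Plancherel's theorem.

Now form a tree whose nodes are sets of slopes. The root is the set of all the slopes. For each node $J$ choose a median $t_J\in J$, and take as its children those of the sets $\{s\in J\st s<t_J\}$ and $\{s\in J\st s>t_J\}$ which are nonempty. There are at most $1+\log_2N$ generations, and the nodes in each generation are disjoint. If $J$ is the last node containing two given slopes (which may be equal), then $t_J$ lies in the closed interval between them. Put
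\[
 F_J=\sum_{j\,:\,s_j\in J}F_j,\qquad G_J=\sum_{j\,:\,s_j\in J}G_j^{t_J}.
\]
For each generation $\mathcal G$ we have $\sum_{J\in\mathcal G}F_J^2\le F^2$. Hence \eqref{pair} gives
\begin{equation}\label{tree}
 \norm{F}_2^2\le2\sum_{b_i\le b_j}\int F_iF_j\le6\sum_J\int F_JG_J
 \le6\norm{F}_2\sum_{\mathcal G}\Bigl(\sum_{J\in\mathcal G}\norm{G_J}_2^2\Bigr)^{1/2}.
\end{equation}

Fix a generation $\mathcal G$. For $J\in\mathcal G$, let $U_Jg$ be the vector with entries $\Pi_Rg$, where $R=R^{t_J}_{j,k}$, $s_j\in J$ and $k\in\mZ$. Each $P_j$ is an intersection of four half-planes, so \eqref{boxes} and four applications of \eqref{cut} give
\[
 \norm{G_J}_2^2\lessapprox\sq{U_Jg}^4 .
\]
By \eqref{boxes}, all the parallelograms $R$ which occur in this generation are nonoverlapping. Plancherel's theorem and \ref{A} therefore give, for $4<\nu<\infty$,
\[
 \sum_{J\in\mathcal G}\norm{U_Jg}_{L^2(\ell^2)}^2\le\norm{g}_2^2,
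 \qquad
 \sum_{J\in\mathcal G}\norm{U_Jg}_{L^\nu(\ell^2)}^\nu\le NC_\nu^\nu\norm{g}_\nu^\nu .
\]
Apply the Riesz--Thorin theorem to the map $g\mapsto(U_Jg)_{J\in\mathcal G}$, whose values are $\ell^2$-valued functions on $\mathcal G\times\mR^2$. Its norm on $L^4$ is at most $C_\nu N^{1/\nu}$. As $\nu$ is arbitrary, $\sum_{J\in\mathcal G}\norm{G_J}_2^2\lessapprox\norm{g}_4^4$. Substituting this in \eqref{tree} completes the proof.
\end{proof}

\begin{theorem}\label{triangles}
If $\Delta_1,\dots,\Delta_N$ are nonoverlapping triangles, then
\[
 \sq{(\Pi_{\Delta_j}g)_j}\lessapprox\norm{g}_4 .
\]
\end{theorem}

\begin{proof}
Divide each triangle into three quadrilaterals according to which barycentric coordinate is largest. It is enough to treat one quadrilateral $Q_j$ from each $\Delta_j$. Dropping the index for the moment, label the barycentric coordinates of $\Delta$ so that
\[
 Q=\{0\le\lambda_1\le\lambda_3,\ 0\le\lambda_2\le\lambda_3\}.
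\]
Then $\lambda_1+\lambda_2\le2/3$ on $Q$. Consider those of the parallelograms
\[
 W_{m,n}=\{\rho^m\le\lambda_1\le\rho^{m+1},\ \rho^n\le\lambda_2\le\rho^{n+1}\}
\]
which meet $Q$. These satisfy $\rho^m+\rho^n\le2/3$. Write $aW$ for the dilate of $W$ by the factor $a$ about its centre. Since $\rho<1.1$, both $\rho^{-m}\lambda_1$ and $\rho^{-n}\lambda_2$ lie in $[0.75,1.35]$ on $6W_{m,n}$. Hence $\lambda_1+\lambda_2\le0.9$ there, and $6W_{m,n}\subseteq\Delta$. Since $1.35/0.75<\rho^8$, the sets $6W_{m,n}$ are disjoint when $m$ and $n$ are confined to fixed residue classes modulo $8$.

Write $W=W_{m,n}$ as $\{z+au+bv\st|a|,|b|\le1\}$, with $|u_1|\ge|v_1|$. Then $v=tu+h$, where $|t|\le1$ and $h$ is vertical. The parallelogram
\[
 P=\{z+au+bh\st|a|\le2,\ |b|\le1\}
\]
has the form considered in Lemma~\ref{parallelograms}, and its slope is that of a side of $\Delta$. Also $W\subseteq P\subseteq3W$, so $P^*\subseteq2P\subseteq6W$.

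Restore the index $j$. Two applications of \eqref{LP}, followed by eight applications of \eqref{cut}, give
\[
 \sq{(\Pi_{Q_j}g)_j}\lessapprox\sq{(\Pi_{Q_j\cap W_{j,m,n}}g)_{j,m,n}}\lessapprox\sq{(\Pi_{P_{j,m,n}}g)_{j,m,n}} .
\]
The last family has at most $2N$ slopes, and it splits into $64$ subfamilies to which Lemma~\ref{parallelograms} applies.
\end{proof}

\section{Step functions as multipliers}\label{S:step}

The zone theorem \cite[Theorem 6.4.1]{Ma} states that, in an arrangement of $r$ lines, the cells which meet any one further line have $O(r)$ edges altogether. It allows us to control how the cells overlap with their reflections.

\begin{theorem}\label{step}
Suppose that $1<p<\infty$ and $\gamma>\beta(p)$. Then every step function $f$ of order $r$ on $\mR^2$ satisfies
\[
 \norm{f}_{M_p}\le C_{p,\gamma}\,r^\gamma\norm{f}_\infty .
\]
\end{theorem}

\begin{proof}
Assume that $\norm{f}_\infty\le1$. Multiplying $f$ by the characteristic function of a large triangle adds three lines, and a bound in $M_p$ passes to bounded pointwise limits. We may therefore assume that $f$ vanishes on the unbounded cells of its arrangement $\mathcal A$. After a rotation, no line of $\mathcal A$ is vertical. We prove two estimates and then interpolate.

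\emph{The estimate in $L^4$.} Cut each bounded cell along the vertical lines through its own vertices. This gives a family $\mathcal T$ of $O(r^2)$ disjoint open trapezoids, some of which may be triangles. A cell with $k$ edges yields fewer than $k$ trapezoids. So, by the zone theorem, any line meets at most $Z=O(r)$ members of $\mathcal T$.

We claim that for each $z\in\mR^2$,
\begin{equation}\label{overlay}
 \#\{(\tau,\tau')\in\mathcal T^2\st\tau\cap(z-\tau')\ne\emptyset\}\le4rZ .
\end{equation}
Each nonempty intersection is a bounded open convex polygon. Its nonvertical sides lie on lines of $\mathcal A$ or of $z-\mathcal A$, so it has an upper side on one of these $2r$ lines. Fix such a line $\ell$. A line $\ell'$ parallel to $\ell$ and just below it meets every intersection which has an upper side on $\ell$. Each of the families $\mathcal T$ and $z-\mathcal T$ cuts out at most $Z$ disjoint open intervals on $\ell'$. Two such families of intervals have at most $2Z$ nonempty pairwise intersections, because these intersections have distinct left endpoints, each of which is the left endpoint of one of the intervals. This proves \eqref{overlay}.

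Write $f(D)g=\sum_\tau a_\tau\Pi_\tau g$, where $|a_\tau|\le1$. The Fourier transform of $\Pi_\tau g\cdot\Pi_{\tau'}g$ vanishes at $z$ unless $\tau$ meets $z-\tau'$. By \eqref{overlay} and Plancherel's theorem,
\[
 \norm{f(D)g}_4^4=\Bigl\lVert\sum_{\tau,\tau'}a_\tau a_{\tau'}\,\Pi_\tau g\cdot\Pi_{\tau'}g\Bigr\rVert_2^2
 \le4rZ\,\sq{(\Pi_\tau g)_\tau}^4 .
\]
Each trapezoid is made up of at most two triangles, so Theorem~\ref{triangles} gives
\begin{equation}\label{four}
 \norm{f}_{M_4}\le C_\epsilon\,r^{1/2+\epsilon},\qquad\epsilon>0 .
\end{equation}

\emph{The estimate for large exponents.} Let $H_i$ be the half-plane above the $i$th line of $\mathcal A$, and let $a_i(t)$ be the jump in $f$ on crossing that line upwards at $\xi_1=t$. Then, almost everywhere,
\[
 f(\xi)=\sum_i a_i(\xi_1)\chi_{H_i}(\xi).
\]
Apart from finitely many points, $\mR$ is divided into at most $r$ intervals on each of which $a_i$ is constant, and $|a_i|\le2$. By the Cauchy--Schwarz inequality and \ref{A}, the multiplier norm of $a_i$ on $L^\nu(\mR)$ is at most $C_\nu r^{1/2}$ for $2\le\nu<\infty$. Hence
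\begin{equation}\label{large}
 \norm{f}_{M_\nu}\le C_\nu\,r^{3/2},\qquad 2\le\nu<\infty .
\end{equation}

For $2\le p\le4$ we have $\beta(p)=1-2/p$, and the theorem follows by interpolating \eqref{four} with $\norm{f}_{M_2}\le1$. For $p>4$ we have $\beta(p)=3/2-4/p$, and it follows by interpolating \eqref{four} with \eqref{large} for sufficiently large $\nu$. Duality gives the case $p<2$.
\end{proof}

\section{Two families of examples}\label{S:examples}

\begin{theorem}\label{examples}
Suppose that $1<p<\infty$, that $1\le q<\infty$ and that $\beta(p)\ge1/q$. Then there is a sequence of smooth functions, supported in $[0,2]^2$, which is bounded in $BV_q(\mR^2)$ and unbounded in $M_p$.
\end{theorem}

\begin{proof}
By duality we may assume that $p\le2$. Then $1/q\le4/p-5/2$ or $1/q\le2/p-1$. In both cases the functions will be finite sums $f=\sum_\alpha\epsilon_\alpha f_\alpha$, where $\epsilon_\alpha=\pm1$ and the $f_\alpha$ are smooth and supported in $[0,2]^2$. Put $K_\alpha(x)=\int f_\alpha(\xi)e^{ix\cdot\xi}\,d\xi$. Apply $f(D)$ to a fixed Schwartz function whose Fourier transform is $1$ on $[0,2]^2$. Khintchine's inequality shows that, for some choice of signs,
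\begin{equation}\label{khin}
 \norm{f}_{M_p}^p\ge c\int\Bigl(\sum_\alpha|K_\alpha(x)|^2\Bigr)^{p/2}dx .
\end{equation}
Fix a nonzero $\psi\in C_c^\infty(0,1)$ with $0\le\psi\le1$. Then $\hat\psi(y)=\int\psi(t)e^{-ity}\,dt$ satisfies $|\hat\psi(y)|\ge c$ for $|y|\le2$. Let $L$ be a large power of $2$, and let $l$ range over the $L$ integers in $[L,2L)$. The constants below do not depend on $L$ or on the signs.

\emph{Case 1: $1/q\le4/p-5/2$.} Put
\[
 m_l=L2^l,\qquad \delta_l=\frac1{L4^l}=\frac{L}{m_l^2},
\]
and let $\Sigma_l$ be the set of the $2^{l-1}$ odd multiples of $2^{-l}$ in $(0,1)$. The sets $\Sigma_l$ are disjoint, and distinct points of their union differ by more than $4^{-L}$. Hence the intervals $(s,s+\delta_l)$, for all $l$ and all $s\in\Sigma_l$, are disjoint subintervals of $(0,1)$. For $s\in\Sigma_l$ and $0\le k<m_l$, let
\[
 b_s(\xi)=\psi\Bigl(\frac{\xi_2-s\xi_1}{\delta_l}\Bigr),\qquad
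 f_{s,k}(\xi)=m_l^{-1/q}\,\psi\bigl(m_l(\xi_1-1)-k\bigr)\,b_s(\xi).
\]

We first bound the variation. Summing over $k$ gives $f=\sum_sa_s(\xi_1)b_s(\xi)$, where $a_s$ vanishes off $(1,2)$ and
\[
 |a_s|^q\le1/m_l,\qquad|a_s(t)-a_s(t')|^q\le C|\pi(t)-\pi(t')| .
\]
Here $\pi(t)$ is the point of $[1,2]$ nearest to $t$. At each point of the strip $1\le\xi_1\le2$, at most one $b_s$ is nonzero. If $f(\xi)\ne f(\eta)$, then one of the two points, say $\xi$, lies in this strip. In the identity
\[
 f(\xi)-f(\eta)=\sum_s\bigl(a_s(\xi_1)-a_s(\eta_1)\bigr)b_s(\xi)+\sum_sa_s(\eta_1)\bigl(b_s(\xi)-b_s(\eta)\bigr)
\]
the first sum then has at most one nonzero term, and the second at most two. Therefore
\[
 |f(\xi)-f(\eta)|^q\le C|\pi(\xi_1)-\pi(\eta_1)|+C\sum_l\frac1{m_l}\sum_{s\in\Sigma_l}|b_s(\xi)-b_s(\eta)| .
\]
Since $\sum_l2^{l-1}/m_l=1/2$, it follows from \eqref{ridge} that $\norm{f}_{BV_q(\mR^2)}\le C$.

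Next, the identity $x\cdot\xi=(x_1+sx_2)\xi_1+x_2(\xi_2-s\xi_1)$ gives
\[
 |K_{s,k}(x)|=m_l^{-1-1/q}\,\delta_l\,\Bigl|\hat\psi\Bigl(\frac{x_1+sx_2}{m_l}\Bigr)\Bigr|\,|\hat\psi(\delta_lx_2)| .
\]
Thus $(\sum_k|K_{s,k}|^2)^{1/2}\ge c\,m_l^{-1/2-1/q}\delta_l$ on the tube
\[
 \Omega_s=\{x\st\delta_l^{-1}<x_2<2\delta_l^{-1},\ |x_1+sx_2|<m_l\}.
\]
Tubes with different $l$ occupy disjoint ranges of $x_2$. Tubes with the same $l$ are disjoint as well, because $|s-s'|x_2>2^{1-l}\delta_l^{-1}=2m_l$ there. For each $l$ the tubes have total area $2^{l-1}\cdot2m_l\delta_l^{-1}=\delta_l^{-2}$. By \eqref{khin},
\[
 \norm{f}_{M_p}^p\ge c\sum_l\delta_l^{\,p-2}m_l^{-p/2-p/q}
 =c\,L^{p-2}\sum_lm_l^{\,4-5p/2-p/q}\ge c\,L^{p-1},
\]
which tends to infinity with $L$.

\emph{Case 2: $1/q\le2/p-1$.} Here $p<2$, and a H\"older continuous example of the usual kind suffices. Divide $[0,1]^2$ into $L$ vertical strips of equal width, indexed by $l$. Divide the $l$th strip into $4^l/L$ squares of side $2^{-l}$. For such a square, with lower left corner $z$, let
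\[
 f_z(\xi)=2^{-l/q}\,\psi(2^l(\xi_1-z_1))\,\psi(2^l(\xi_2-z_2)).
\]
The supports are disjoint, so $|f(\xi)-f(\eta)|^q\le C|\xi-\eta|$. Moreover $f$ is unchanged when both coordinates are truncated to $[0,1]$. So \eqref{ridge} again gives $\norm{f}_{BV_q(\mR^2)}\le C$. For $|x|\le2^l$ we have $|K_z(x)|\ge c\,2^{-l/q}4^{-l}$. Using the squares of the $l$th strip on the annulus $2^{l-1}<|x|<2^l$, we obtain from \eqref{khin} that
\[
 \norm{f}_{M_p}^p\ge c\,L^{-p/2}\sum_l2^{l(2-p-p/q)}\ge c\,L^{1-p/2}.
\]
This also tends to infinity with $L$.
\end{proof}

\section{The main theorem}\label{S:main}

\begin{theorem}\label{main}
Suppose that $1<p<\infty$ and $1\le q<\infty$, and let $\beta(p)$ be given by \eqref{beta}. Then $BV_q(\mR^2)\subseteq M_p$ if and only if $\beta(p)<1/q$, and in that case
\[
 \norm{f}_{M_p}\le C_{p,q}\norm{f}_{BV_q(\mR^2)} .
\]
In particular, $BV(\mR^2)\subseteq M_p$ if and only if $8/7<p<8$.
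\end{theorem}

\begin{proof}
Suppose that $\beta(p)<\gamma<1/q$ and that $\norm{f}_{BV_q(\mR^2)}\le1$. The step functions $f_k$ of Theorem~\ref{approx} converge uniformly to $f$, so $f$ is Borel measurable. By Theorem~\ref{step},
\[
 \norm{f_1}_{M_p}\le C,\qquad\norm{f_{k+1}-f_k}_{M_p}\le C(k2^k)^\gamma\,2^{-k/q}.
\]
These bounds are summable, and so $\norm{f}_{M_p}\le C_{p,q}$.

Conversely, if $BV_q(\mR^2)\subseteq M_p$, then the inclusion is bounded by the closed graph theorem. Theorem~\ref{examples} shows that this forces $\beta(p)<1/q$.
\end{proof}

\section{An application to operator theory}\label{S:operators}

A function in $BV(\sigma(T))$ may be discontinuous, and it is defined only on the spectrum, so Theorem~\ref{main} cannot simply be transferred. Instead we transfer Theorem~\ref{step}, and then approximate on the spectrum itself.

Fix a nondecreasing function $u\in C^\infty(\mR)$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Put $u_1(t)=u(t)$, $u_{-1}(t)=u(-t)$ and $u_0=1-u_1-u_{-1}$. Let $\mathcal S_r$ be the set of functions
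\begin{equation}\label{smoothed}
 \phi=\sum_{e\in\{-1,0,1\}^r}c_e\prod_{i=1}^ru_{e_i}(\lambda_i),
\end{equation}
where the $\lambda_i$ are affine and $|c_e|\le1$. Let $t_1,\dots,t_r$ be independent random variables with distribution function $u$. Then $u_1(\lambda_i)$, $u_{-1}(\lambda_i)$ and $u_0(\lambda_i)$ are the probabilities that $\lambda_i>t_i$, that $\lambda_i<-t_i$ and that $|\lambda_i|\le t_i$. Consequently
\begin{equation}\label{average}
 \text{each $\phi\in\mathcal S_r$ is an average of step functions of order $2r$ bounded by $1$.}
\end{equation}
We shall also use the functions $v_{n,t}(\xi)=u(2^n(\xi_1-t))$ for $n\ge0$. With $c_0=\int_0^2(1-u)$, they satisfy
\begin{equation}\label{ramp}
 \int_{-a}^av_{n,t}(\xi)\,dt=\xi_1+a-c_02^{-n},\qquad|\xi_1|<a-2 .
\end{equation}
Recall that if $\Phi$ is a $C^\infty(\mR^2)$ functional calculus for $T$, then $\Phi(\phi)=0$ whenever $\supp\phi$ is disjoint from $\sigma(T)$ \cite[Theorem 3.1.6]{CF}.

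\begin{theorem}\label{criterion}
Let $\Phi$ be a $C^\infty(\mR^2)$ functional calculus for an operator $T$ on a reflexive Banach space $X$. Suppose that there are constants $K$ and $0<\gamma<1$ such that
\begin{equation}\label{growth}
 \norm{\Phi(\phi)}\le Kr^\gamma,\qquad\phi\in\mathcal S_r,\quad r\ge1 .
\end{equation}
Then $T$ has a $BV(\sigma(T))$ functional calculus of norm at most $C_\gamma K$.
\end{theorem}

\begin{proof}
Write $\sigma=\sigma(T)$. We first construct a projection for each face, then define the calculus on step functions, and finally pass to the limit.

Let $\lambda$ be affine. The operators $P_n=\Phi(u(2^n\lambda))$ commute, have norm at most $K$, and satisfy $P_mP_n=P_n$ for $m>n$. Hence $P_n\to I$ strongly on the closed linear span $Y$ of their ranges. Given $x\in X$, let $y\in Y$ be the weak limit of a subsequence of $(P_mx)$. Then $P_nx=P_ny\to y$. Thus $(P_n)$ converges strongly, and its limit is a projection. It follows that the strong limits
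\[
 E_j(\lambda)=\lim_n\Phi(u_j(2^n\lambda)),\qquad j=-1,0,1,
\]
are disjoint projections with sum $I$. The projections obtained from different affine functions all commute.

Given $\lambda_1,\dots,\lambda_r$ and $e\in\{-1,0,1\}^r$, put $E_e=\prod_iE_{e_i}(\lambda_i)$. These too are disjoint projections with sum $I$. We claim that $E_e=0$ if no point of $\sigma$ has sign vector $e$. Indeed $E_e$ is the iterated strong limit
\[
 \lim_n\lim_m\Phi\Bigl(\prod_{e_i\ne0}u_{e_i}(2^n\lambda_i)\prod_{e_i=0}u_0(2^m\lambda_i)\Bigr).
\]
The function here is supported in the closed set where $e_i\lambda_i\ge2^{-n}$ for $e_i\ne0$ and $|\lambda_i|\le2^{1-m}$ for $e_i=0$. For fixed $n$ these sets decrease with $m$, and every point of their intersection has sign vector $e$. Since $\sigma$ is compact, they miss $\sigma$ for large $m$. This proves the claim.

Let $f$ be a step function on $\sigma$ for the arrangement given by $\lambda_1,\dots,\lambda_r$. Let $c_e$ be its value at the points of $\sigma$ with sign vector $e$, taking $c_e=0$ if there are none, and put $\Psi(f)=\sum_ec_eE_e$. By the claim, this operator does not change when further affine functions are added to the list. So $\Psi$ is a well-defined unital homomorphism on the algebra of step functions on $\sigma$. Also $\Psi(f)$ is the strong limit of $\Phi(\phi_n)$, where $\phi_n$ is given by \eqref{smoothed} with $2^n\lambda_i$ in place of $\lambda_i$. By \eqref{growth},
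\begin{equation}\label{stepbound}
 \norm{\Psi(f)}\le Kr^\gamma\sup_\sigma|f| .
\end{equation}

Now let $f\in BV(\sigma)$. By Theorem~\ref{approx} there are step functions $f_k$ on $\sigma$ of order $O(k2^k)$ with $\norm{f-f_k}_\infty=O(2^{-k})$. Since $\sum_k(k2^k)^\gamma2^{-k}<\infty$, the bound \eqref{stepbound} shows that $\Psi(f_k)$ converges in norm for every sequence with these two properties. It also shows that the limit $\Psi(f)$ does not depend on the sequence, and that $\norm{\Psi(f)}\le C_\gamma K\norm{f}_{BV(\sigma)}$. Sums and products of such sequences have the same two properties, so $\Psi$ is a unital homomorphism on $BV(\sigma)$.

It remains to check that $\Psi(\zeta)=T$. Choose an integer $a$ with $|\xi_1|<a-2$ on $\sigma$. Applying $\Phi$ to \eqref{ramp} and letting $n\to\infty$ gives
\[
 \int_{-a}^aE_1(\xi_1-t)x\,dt=\Phi(\xi_1)x+ax,\qquad x\in X .
\]
The left-hand side equals $\int_0^1\Psi(h_{k,s})x\,ds$, where
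\[
 h_{k,s}=2^{-k}\sum_{-a2^k\le j<a2^k}\chi_{\{\xi_1>(j+s)2^{-k}\}} .
\]
This step function has order $a2^{k+1}$, and it is within $2^{-k}$ of $\xi_1+a$ on $\sigma$. By \eqref{stepbound}, $\Psi(h_{k,s})\to\Psi(\xi_1)+aI$ uniformly in $s$. Hence $\Psi(\xi_1)=\Phi(\xi_1)$. The same argument applies to $\xi_2$, and so $\Psi(\zeta)=\Phi(\zeta)=T$.
\end{proof}

The proof provides an integration theory. The operator $\Psi(f)$ is a norm limit of Riemann sums $\sum_ef(z_e)E_e$, with one point $z_e\in\sigma(T)$ chosen from each face which meets the spectrum.

\begin{theorem}\label{spectral}
For $1<p<\infty$ the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $8/7<p<8$.
\item Every normal-equivalent operator $T$ on a closed subspace of an $L^p$ space has a $BV(\sigma(T))$ functional calculus.
\item Every normal-equivalent operator on $L^p(\mR^2)$ is an $AC(\sigma)$ operator for some compact set $\sigma$.
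\end{enumerate}
When these hold, the calculus in (ii) can be taken to have norm at most $C_pM^2$, with $M$ as in \eqref{group}.
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii). Let $U_v=e^{i(v_1A+v_2B)}$. For a Schwartz function $\phi(\xi)=\int k(v)e^{iv\cdot\xi}\,dv$, put $\Phi(\phi)=\int k(v)U_v\,dv$. This map is multiplicative. The transference theorem of Coifman and Weiss (\cite[Theorem 2.4]{CW}; see also \cite{BG}) states that, on a closed subspace of an $L^p$ space,
\[
 \norm{\Phi(\phi)}\le M^2\norm{\phi}_{M_p}.
\]
The function $v\mapsto U_v$ is entire on $\mC^2$, and bounded there by $Me^{(\norm{A}+\norm{B})|\operatorname{Im}v|}$. By the Paley--Wiener--Schwartz theorem, $\Phi$ is a distribution with compact support. It therefore extends to a continuous homomorphism on $C^\infty(\mR^2)$ with $\Phi(e^{iv\cdot\xi})=U_v$. In particular $\Phi(1)=I$, and differentiating at $v=0$ gives $\Phi(\zeta)=T$.

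Any $\phi\in C^\infty(\mR^2)$ may be multiplied by a large dilate of a fixed smooth cut-off function without changing $\Phi(\phi)$. These dilates all have the same norm in $M_p$, so $\norm{\Phi(\phi)}\le CM^2\norm{\phi}_{M_p}$ for every smooth multiplier $\phi$. Choose $\gamma$ with $\beta(p)<\gamma<1$. By \eqref{average} and Theorem~\ref{step}, the bound \eqref{growth} holds with $K=C_pM^2$. Now apply Theorem~\ref{criterion}.

(ii)$\Rightarrow$(iii) follows by restricting the calculus to $AC(\sigma(T))$.

(iii)$\Rightarrow$(i). Let $R=[-3,3]^2$. The formula
\[
 \Phi(\phi)=(\phi\chi_R)(D)+\phi(0)(I-\Pi_R)
\]
defines a $C^\infty(\mR^2)$ functional calculus for the operator $T=\Phi(\xi_1)+i\Phi(\xi_2)$ on $L^p(\mR^2)$. The operator $\Phi(e^{iv\cdot\xi})$ is a translation on the range of $\Pi_R$ and the identity on its kernel, so $T$ is normal-equivalent. By (iii), $T$ has an $AC(\sigma)$ functional calculus $\Theta$. We regard $\Theta$ also as a $C^\infty(\mR^2)$ functional calculus, and show that it must agree with $\Phi$.

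We first show that $\Theta(\phi)\Phi(\theta)=0$ if $\phi,\theta\in C^\infty(\mR^2)$ have disjoint supports. After multiplying by a cut-off function we may take the supports to be compact. The expressions
\[
 \Theta\Bigl(\frac{\phi}{w-\zeta}\Bigr)\Phi(\theta)\quad(w\notin\supp\phi),\qquad
 \Theta(\phi)\Phi\Bigl(\frac{\theta}{w-\zeta}\Bigr)\quad(w\notin\supp\theta)
\]
agree where both are defined, since $\Theta(w-\zeta)=w-T=\Phi(w-\zeta)$. Together they define an entire function $G(w)$ which vanishes at infinity. So $G=0$, and $\Theta(\phi)\Phi(\theta)=(w-T)G(w)=0$.

Put $D_{n,t}=\Theta(v_{n,t})-\Phi(v_{n,t})$. These operators are uniformly bounded, by \eqref{ridge} and M.~Riesz's theorem. The support of $u_{-1}(2^{n-2}(\xi_1-t))$ misses that of $v_{n,t}$, and the support of $u_1(2^{n-2}(\xi_1-t))$ misses that of $1-v_{n,t}$. Therefore
\[
 D_{n,t}=D_{n,t}\,\Phi\bigl(u_0(2^{n-2}(\xi_1-t))\bigr).
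\]
For $t\ne0$ the last factor tends strongly to zero on $L^2$ as $n\to\infty$. It is uniformly bounded on each $L^\nu$ with $1<\nu<\infty$, so by H\"older's inequality it tends strongly to zero on $L^p$. Taking $a$ large in \eqref{ramp}, we find by dominated convergence that
\[
 \bigl(\Theta(\xi_1)-\Phi(\xi_1)\bigr)g=\int_{-a}^aD_{n,t}\,g\,dt\longrightarrow0,\qquad g\in L^p .
\]
Thus $\Theta$ and $\Phi$ agree on $\xi_1$ as well as on $\zeta$. They therefore agree on the polynomials, and so on $C^\infty(\mR^2)$.

It follows that $\norm{f}_{M_p}=\norm{\Theta(f)}\le\norm{\Theta}\,\norm{f}_{BV(\mR^2)}$ for every smooth $f$ supported in $[0,2]^2$. By Theorem~\ref{examples}, $\beta(p)<1$.
\end{proof}

For the operator $T$ in the last part of the proof, the half-plane projections $E_1(\lambda)$ exist, commute and are uniformly bounded for every $1<p<\infty$. On $L^8(\mR^2)$, for instance, these properties are therefore not enough to make $T$ an $AC(\sigma)$ operator.

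Theorem~\ref{criterion} also applies to operators which do not come from bounded groups. Concrete operators often act on a scale of $L^p$ spaces and are normal on $L^2$. (For such scales in the case of real spectrum, see \cite{DT}.) In the interior of the scale, an $AC(\sigma)$ functional calculus can always be moved to the spectrum and extended to the functions of bounded variation.

\begin{corollary}\label{interp}
Let $T$ be a normal operator on $L^2(\Omega)$, let $\sigma\supseteq\sigma(T)$ be compact, and let $1\le p_0<\infty$. Suppose that
\[
 \norm{f(T)g}_{p_0}\le K\norm{f}_{BV(\sigma)}\norm{g}_{p_0},\qquad f\in AC(\sigma),\quad g\in L^2\cap L^{p_0}.
\]
Then for each $p$ strictly between $p_0$ and $2$, the operator $T_p$ which $T$ induces on $L^p(\Omega)$ has a $BV(\sigma(T_p))$ functional calculus.
\end{corollary}

\begin{proof}
By the Riesz--Thorin theorem, $\phi\mapsto\phi(T)$ induces a $C^\infty(\mR^2)$ functional calculus for $T_p$. A step function $f$ of order $r$ which is bounded by $1$ satisfies
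\[
 |f(\xi)-f(\eta)|\le2\sum_{i=1}^r|\sgn\lambda_i(\xi)-\sgn\lambda_i(\eta)|,
\]
and so has variation at most $4r$ by \eqref{ridge}. If $\phi\in\mathcal S_r$, then \eqref{average} shows that $\phi(T)$ has norm at most $9Kr$ on $L^{p_0}$ and at most $1$ on $L^2$. Its norm on $L^p$ is thus at most $(9Kr)^\gamma$, where $0<\gamma<1$ is given by $1/p=\gamma/p_0+(1-\gamma)/2$. Now apply Theorem~\ref{criterion}.
\end{proof}

\end{document}
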